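\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern, microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimH}{\dim_{\mathrm H}}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}

\title[Dimension reduction by quasisymmetric maps]
{The obstruction to dimension reduction by quasisymmetric maps}
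\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 30L10; Secondary 28A78, 28A80, 91A44}

\keywords{Conformal dimension, Hausdorff dimension, quasisymmetric map,
modulus, Frostman lemma, Borel determinacy}

\begin{document}

\begin{abstract}
Conformal dimension measures how far quasisymmetric maps can lower Hausdorff
dimension. Its lower bounds usually come from large families of curves, or of
sets that resemble curves. We prove that such families are the only
obstruction: a uniformly perfect Borel subset of a compact doubling space has
conformal dimension at least $p$ if and only if its compact subsets that look
connected at most scales form a family of positive discrete $p$-modulus. As
applications, we characterize the quasisymmetrically minimal Borel subsets of
an interval, and show that conformal dimension is superadditive under products
and stable under finite closed unions of such spaces.
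\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

A metric $D$ on a metric space $(X,d)$ will be called \emph{quasisymmetric} if
there is a homeomorphism $\eta$ of $[0,\infty)$ such that
$D(x,y)/D(x,z)\le\eta\bigl(d(x,y)/d(x,z)\bigr)$ whenever $x\ne z$. The
\emph{conformal dimension} of $X$, which originates in the work of
Pansu~\cite{Pansu}, is
\begin{equation}\label{eq-Cdim}
\Cdim X=\inf\{\dimH(X,D)\colon D\text{ is a quasisymmetric metric on }X\}.
\end{equation}
The space is \emph{minimal} if $\Cdim X=\dimH X$.

Kovalev~\cite{KovalevHolder} recently showed that bi-H\"older maps can push the
Hausdorff dimension of any bounded Euclidean set down to its integer part, up
to an arbitrarily small error. Quasisymmetric maps cannot do this, because
$E\times[0,1]$ is minimal for every nonempty compact set
$E\subset\R^n$~\cite{BishopTyson}. In this example the reduction is prevented
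by a large family of curves, but there are also minimal sets that contain no
curves at all~\cite{BishopTyson,Hakobyan}. We identify what prevents the
reduction in general.

Throughout the paper $(Z,d)$ is a compact doubling metric space with
$\diam Z\le1$. A set $X\subset Z$ is \emph{uniformly perfect} if it is nonempty
and there is $c>0$ such that $X$ meets $B(x,r)\setminus B(x,cr)$ for all
$x\in X$ and $0<r\le1$. A \emph{$\delta$-chain} is a finite sequence of points
in which consecutive terms are at distance at most $\delta$. A set is
\emph{$\delta$-connected} if any two of its points are joined by a
$\delta$-chain within the set.

Let $0<\eps<1$, let $\Gamma\subset Z$ be a nonempty compact set, and let
$x\in\Gamma$. An integer $j\ge1$ is an \emph{$\eps$-break} of $\Gamma$ at $x$
if no $\eps2^{-j}$-chain in $\Gamma$ joins $x$ to a point at distance at least
$2^{-j}$ from $x$. We call $\Gamma$ an \emph{$\eps$-thread} if
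\begin{equation}\label{eq-thread}
\limsup_{n\to\infty}\frac1n\,
\#\{j\le n\colon j\text{ is an $\eps$-break of $\Gamma$ at }x\}\le\eps
\qquad\text{for every }x\in\Gamma.
\end{equation}
A nondegenerate continuum has no breaks, so it is an $\eps$-thread for every
$\eps$. Threads can also be totally disconnected.

For each $j\ge0$ fix a maximal $2^{-j}$-separated subset of $Z$, and let
$\BB_j$ be the family of open balls of radius $2^{1-j}$ indexed by its points.
Let $\BB$ be the disjoint union of the families $\BB_j$. For
$\rho\colon\BB\to[0,\infty)$, the \emph{$\rho$-length} of a set $\Gamma$ is
\[
\len_\rho\Gamma=\sum_{B\in\BB,\ B\cap\Gamma\ne\varnothing}\rho(B).
\]

\begin{theorem}\label{thm-main}
Let $X\subset Z$ be a uniformly perfect Borel set and let $0<p<\infty$. The
following are equivalent.
\begin{itemize}
\item[(a)] $\Cdim X\ge p$.
\item[(b)] For every $\eps\in(0,1)$ and every $\rho\colon\BB\to[0,\infty)$ with
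$\sum_B\rho(B)^p<\infty$, the set $X$ contains an $\eps$-thread of finite
$\rho$-length.
\end{itemize}
If $p>1$, they are also equivalent to the following.
\begin{itemize}
\item[(c)] For every $\eps\in(0,1)$ there is a random compact set $\Gamma$
which is almost surely an $\eps$-thread contained in $X$, and which satisfies
\begin{equation}\label{eq-energy}
\sum_{B\in\BB}\PP(\Gamma\cap B\ne\varnothing)^{p/(p-1)}<\infty.
\end{equation}
\end{itemize}
In addition, $\Cdim X$ can be computed from the quasisymmetric metrics that
are defined on all of $Z$.
\end{theorem}

Condition (b) is a discrete form of Fuglede's criterion for a family to have
positive $p$-modulus. Condition (c) plays the part of Frostman's lemma, with a
random thread in place of a random point. No self-similarity or Ahlfors
regularity is assumed, and no background measure is involved.

\begin{corollary}\label{cor-main}
Let $X\subset Z$ be a uniformly perfect Borel set.
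\begin{itemize}
\item[(i)] If $X$ contains an $\eps$-thread for every $\eps$, then
$\Cdim X\ge1$. Otherwise $\Cdim X=0$.
\item[(ii)] If $\Cdim X>0$, then for every $\eps$ the set $X$ contains an
$\eps$-thread of Hausdorff dimension at most $\dimH X/\Cdim X$.
\item[(iii)] Some $\sigma$-compact subset of $X$ has the same conformal
dimension as $X$.
\end{itemize}
\end{corollary}

On the line the reduction can be performed by a singular increasing function,
and uniform perfectness is not needed.

\begin{theorem}\label{thm-line}
Let $E\subset[0,1]$ be a Borel set. If $E$ contains an $\eps$-thread for every
$\eps$, then $\dimH f(E)=1$ for every quasisymmetric homeomorphism $f$ of $\R$.
Otherwise the infimum of $\dimH f(E)$ over such homeomorphisms is $0$.
\end{theorem}

The method also shows that conformal dimension obeys two of the basic laws of
Hausdorff dimension. Products carry the maximum metric.

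\begin{theorem}\label{thm-laws}
Let $X_1$ and $X_2$ be uniformly perfect Borel subsets of compact doubling
spaces. Then
\begin{equation}\label{eq-product}
\Cdim(X_1\times X_2)\ge\Cdim X_1+\Cdim X_2.
\end{equation}
If $X_1$ and $X_2$ lie in the same space and are closed in their union, then
\begin{equation}\label{eq-union}
\Cdim(X_1\cup X_2)=\max\{\Cdim X_1,\Cdim X_2\}.
\end{equation}
\end{theorem}

Inequality~\eqref{eq-product} is strict for the product of the middle-thirds
Cantor set and an interval. Closedness cannot be omitted from~\eqref{eq-union}:
by~\cite{Tukia} and~\cite{KovalevGap}, an interval is the union of two sets of
conformal dimension zero.

The implication from (b) to (a) belongs to a long line of lower bounds. Pansu~\cite{Pansu}
and Tyson~\cite{Tyson} used families of curves; see
\cite[Chapter 4]{MackayTyson}. Hakobyan~\cite{Hakobyan} replaced curves by
sets of conformal dimension at least one, and Binder, Hakobyan and
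Li~\cite{BHL} developed this idea to prove that the Brownian graph is minimal.
Counting the proportion of exceptional scales, as in~\eqref{eq-thread}, is
familiar from mean porosity~\cite{KoskelaRohde}. The main content of
Theorem~\ref{thm-main} is the converse implication.

Converses were known for the Assouad and Ahlfors regular versions of conformal
dimension. Following Keith and Laakso~\cite{KeithLaakso}, these versions were
identified with a critical exponent of combinatorial modulus by Carrasco
Piaggio~\cite{Carrasco}, by Keith and Kleiner in unpublished work, and by
Murugan~\cite{Murugan}. That exponent is governed by the worst locations and
scales, and it can be much larger than~\eqref{eq-Cdim}.
Eriksson-Bique~\cite{ErikssonBique} used a modulus for covers by balls of
different sizes to show that the two agree under assumptions of
quasiself-similarity or the combinatorial Loewner property. For general sets,
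Kovalev~\cite{KovalevGap} proved that $\Cdim X\notin(0,1)$; in our setting,
Corollary~\ref{cor-main}(i) recovers this and decides which alternative occurs.
The reductions of Tukia~\cite{Tukia}, Romney~\cite{Romney}, and Qiu and
Wang~\cite{QiuWang} apply to suitably chosen sets of full measure. The question
of which subsets of the line are minimal has been studied through sufficient
conditions for Cantor and Moran sets; see~\cite{Hakobyan,LiLiLiu} and the
references there. Products of Sierpi\'nski carpets and of related spaces are
treated in~\cite{AnttilaEB}.

Our proof is based on a game in which one player assigns sizes and masses to
small balls, while the other descends toward a point of $X$. Winning strategies
of the first player can be assembled into a quasisymmetric metric. A winning
strategy of the second player yields threads. The construction of a metric from
weights (Section~\ref{sec-metric}) is a variant of the ones
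in~\cite{KeithLaakso,Carrasco}. Games that compute the Hausdorff dimension of
Borel sets in a fixed metric appear in~\cite{CFJ,DFSU}, and our way of reading
numerical weights off a strategy follows an idea of
Martin~\cite{MartinBlackwell}. The passage from (b) to (c) is an instance of
the duality between modulus and probability measures; compare~\cite{ADS}.

For $X\subset\R^n$ with $n\ge2$, the metrics constructed here need not come
from self-maps of $\R^n$. We do not have a similar characterization for the
infimum of dimension over quasiconformal self-maps.

\section{A metric built from weights}\label{sec-metric}

Let $L\ge100$ be an integer, and put
\[
r_n=2^{-Ln}\qquad(n\ge0).
\]
In the next lemma, $w_n(x)$ is the intended new size of the ball $B(x,r_n)$.

\begin{lemma}\label{lem-metric}
Let $w_n\colon Z\to(0,1]$, $n\ge0$, be functions. Suppose that there is a
constant $K$ such that, for every $n$,
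\begin{itemize}
\item[(i)] $w_n/K\le w_{n+1}\le w_n/2$;
\item[(ii)] $w_n(x)\le Kw_n(y)$ whenever $d(x,y)\le2r_n$;
\item[(iii)] $\sum_iw_{n+1}(z_i)\ge w_n(z_1)$ for every $3r_{n+1}$-chain
$z_1,z_2,\dots$ of diameter at least $r_n/4$.
\end{itemize}
Then there is a quasisymmetric metric $D$ on $Z$ such that $D(x,y)\le w_n(x)$
whenever $d(x,y)\le r_n$.
\end{lemma}

\begin{proof}
A \emph{piece of level $n$} is a pair $(A,n)$, where $A\subset Z$ is a nonempty
finite set with $\diam A\le r_n$. Its cost is $\min_Aw_n$. Let $D(x,y)$ be the
infimum of the total cost of finite sequences of pieces in which the first
contains $x$, the last contains $y$, and consecutive pieces intersect. Then $D$
is a pseudometric that satisfies the stated upper bound.

Fix $x\ne y$. An \emph{$n$-route} is a sequence of pieces $A_1,\dots,A_t$ of
levels at most $n$, possibly with $t=0$, such that consecutive sets in the list
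$\{x\},A_1,\dots,A_t,\{y\}$ are at distance at most $r_n$. We claim that every
$(n+1)$-route can be replaced by an $n$-route of no greater cost.

Consider a maximal run of consecutive pieces of level $n+1$, and choose in each
of them a point where $w_{n+1}$ is smallest. These points form a
$3r_{n+1}$-chain, whose ends are within $2r_{n+1}$ of the sets adjacent to the
run. Cut this chain into consecutive blocks, ending each block as soon as its
diameter reaches $r_n/4$. What remains at the end is empty or has diameter less
than $r_n/4$, and we discard it. Each block has diameter at most
$r_n/4+3r_{n+1}$, so it can be used as a piece of level $n$. By (iii), its cost
does not exceed the total cost of the pieces it replaces. After doing this for
every run, consecutive sets are at distance at most $r_n/4+5r_{n+1}\le r_n$.
This proves the claim.

Let $n(x,y)$ be the least integer $k$ with $r_k<d(x,y)$. A sequence competing
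in the definition of $D(x,y)$ is an $n$-route for all large $n$. By the claim,
it can be replaced by a $k$-route with $k=n(x,y)$, and such a route is not
empty. If its first piece has level $i\le k$, then this piece lies within
$2r_i$ of $x$, so it costs at least $w_i(x)/K\ge w_k(x)/K$. Since
$d(x,y)\le r_{k-1}$, we conclude that
\[
K^{-1}w_{n(x,y)}(x)\le D(x,y)\le Kw_{n(x,y)}(x).
\]
In particular, $D$ is a metric. If $0<d(x,y)\le t\,d(x,z)$, then the integer
$l=n(x,y)-n(x,z)$ satisfies $2^{-L(l+1)}<t$, and (i) gives
$D(x,y)/D(x,z)\le K^2\max\{2^{-l},K^{-l}\}$. Hence $D$ is quasisymmetric.
\end{proof}

\section{A game of sizes and masses}\label{sec-game}

Let $V_n$ be a maximal $r_n$-separated subset of $Z$. Its points are the
\emph{vertices of level $n$}, and vertices of different levels are regarded as
distinct. Since $Z$ is doubling, there are constants $\gamma$ and $N$,
independent of $L$, such that
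\begin{equation}\label{eq-doubling}
\#V_n\le Nr_n^{-\gamma},\qquad
\#\{v\in V_n\colon d(v,x)\le5r_n\}\le N\quad(x\in Z).
\end{equation}
The set of \emph{successors} of $v\in V_n$ is
$S(v)=\{c\in V_{n+1}\colon d(c,v)\le3r_n\}$; it is not empty. A \emph{path} is
a sequence of vertices, each a successor of the previous one. The level of a
finite path $h$ is the level of its last vertex, and $hc$ denotes $h$ followed
by $c$. An infinite path $(v_n)$ converges to a point $x$ with
\begin{equation}\label{eq-limit}
d(x,v_n)\le4r_n.
\end{equation}
By~\eqref{eq-doubling}, at most $N^n$ paths lead from a given vertex to a given
vertex of level $n$.

A \emph{bridge} at $v\in V_n$ is a $5r_{n+1}$-connected set $G\subset S(v)$
with $\diam G\ge L^{-5}r_n$. Put $\lambda=2^{-L^2}$. A function
$\sigma\colon S(v)\to(0,\infty)$ is \emph{admissible at $v$} if
\begin{equation}\label{eq-admissible}
\sigma\ge\lambda\qquad\text{and}\qquad
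\sum_{c\in G}\sigma(c)\ge\frac1L\quad\text{for every bridge $G$ at $v$}.
\end{equation}
For example, the constant function $1$ is admissible.

Let $T$ be a nonempty set of finite paths with a common first vertex, which
contains the nonempty initial segments of its members. A \emph{branch} of $T$
is an infinite path whose nonempty finite initial segments belong to $T$. Given
$m\colon T\to(0,1]$, we call $(T,m)$ a \emph{$p$-tree in $X$} if every branch
of $T$ converges to a point of $X$, and
\begin{equation}\label{eq-tree}
m(h)\le4\sum_{c\colon hc\in T}\sigma(c)^p\,m(hc)
\end{equation}
whenever $h\in T$ and $\sigma$ is admissible at the last vertex of $h$.
By~\eqref{eq-tree}, each member of a $p$-tree extends to a branch. Since the
sets $S(v)$ are finite, the limits of the branches form a compact subset
of~$X$.

\begin{proposition}\label{prop-dichotomy}
Let $X\subset Z$ be a Borel set, $p>0$, and $L\ge100$. Then there is a $p$-tree
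in $X$, or there is a quasisymmetric metric $D$ on $Z$ with $\dimH(X,D)<p$.
\end{proposition}

For each vertex $v_*\in V_k$ we define a game $\GG(v_*)$. It starts at $v_*$
with the \emph{capital} $4^k\,\#V_k$. When the current vertex is $v$, Player~I
chooses a function $\sigma$ admissible at $v$ and a probability vector $\nu$ on
$S(v)$ with positive entries. Player~II then chooses the next vertex
$c\in S(v)$, and the capital is multiplied by
\[
2\sigma(c)^p/\nu(c).
\]
Player~II wins if the capital never falls below $1$ and the resulting infinite
path converges to a point of $X$. Otherwise Player~I wins.

We use Martin's theorem~\cite{MartinBorel}, in the form given
in~\cite[Theorem 20.5]{Kechris}: in an infinite game of perfect information
with an arbitrary set of moves, one of the players has a winning strategy
provided that the winning set is Borel in the product of the discrete
topologies. The limit point is a continuous function of the play, so the
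theorem applies to $\GG(v_*)$. Thus Proposition~\ref{prop-dichotomy} follows
from the next two lemmas.

\begin{lemma}\label{lem-second}
If Player~II has a winning strategy in some game $\GG(v_*)$, then there is a
$p$-tree in $X$.
\end{lemma}

\begin{proof}
Fix the strategy. We construct $T$ recursively, attaching to each $h\in T$ a
finite play that follows the strategy and visits the vertices of $h$. We let
$m(h)$ be the reciprocal of the capital at the end of this play. To begin,
attach the empty play to the path $(v_*)$.

Suppose that $h\in T$ ends at $v$. For $c\in S(v)$, let $q(c)$ be the supremum
of $\nu(c)/\sigma(c)^p$ over those moves $(\sigma,\nu)$ which, when made after
the play attached to $h$, are answered by $c$. Put $q(c)=0$ if there is no such
move, and note that $q(c)\le\lambda^{-p}$. Every admissible $\sigma$ satisfies
\begin{equation}\label{eq-q}
\sum_{c\in S(v)}\sigma(c)^pq(c)\ge1.
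\end{equation}
Otherwise some probability vector $\nu$ would satisfy
$\nu(c)>\sigma(c)^pq(c)$ for all $c$, and no vertex could be the answer to
$(\sigma,\nu)$.

For each $c$ with $q(c)>0$, put $hc$ into $T$ and extend the play by a move
that is answered by $c$ and has $\nu(c)/\sigma(c)^p\ge q(c)/2$. Then
$m(hc)\ge m(h)q(c)/4$, so~\eqref{eq-q} implies~\eqref{eq-tree}. Each branch of
$T$ comes from an infinite play won by Player~II. Therefore $m\le1$, and all
branches converge to points of $X$.
\end{proof}

\begin{lemma}\label{lem-first}
If Player~I has a winning strategy in every game $\GG(v_*)$, then there is a
quasisymmetric metric $D$ on $Z$ with $\dimH(X,D)<p$.
\end{lemma}

\begin{proof}
Fix a winning strategy in each game. By induction on $n$ we define a function
$w_n\colon Z\to(0,1]$, and attach to each $v\in V_n$ a number $u(v)>0$ and a
finite play of one of the games. This play ends at $v$, it follows the strategy
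of Player~I, and its capital has never been below $1$. Its final capital is
denoted by $\kappa(v)$. The induction preserves the following two properties:
\begin{gather}
\log_2w_n\text{ is Lipschitz with constant }L^3/r_n;\label{eq-lip}\\
\text{for each $x\in Z$ there is $v\in V_n$ with }
d(x,v)\le2r_n\text{ and }w_n(x)\le u(v).\label{eq-invariant}
\end{gather}
By~\eqref{eq-lip}, the function $w_n$ varies by at most a factor of $2$ on any
set of diameter at most $L^{-3}r_n$.

To \emph{restart} at $v$ means to set $u(v)=1$ and attach to $v$ the empty play
of $\GG(v)$. Put $w_0=1$ and restart at every vertex of level $0$.

\smallskip\noindent\emph{Step 1: the induction.}
Suppose that level $n$ is complete. For $v\in V_n$ let $(\sigma_v,\nu_v)$ be
the next move of Player~I in the play attached to $v$. Say that $v$ is
\emph{eligible} for $c\in V_{n+1}$ if $c\in S(v)$ and $w_n(c)\le2u(v)$.
By~\eqref{eq-invariant}, each $c$ has an eligible vertex. Choose one for which
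$\sigma_v(c)$ is largest, and call it the \emph{parent} of $c$. With $v$
denoting the parent, put
\[
s(c)=\min\Bigl\{\frac12,\frac{\sigma_v(c)}4\Bigr\},\qquad
u'(c)=u(v)\sigma_v(c),\qquad
\kappa'(c)=\frac{2\sigma_v(c)^p}{\nu_v(c)}\,\kappa(v).
\]
If $\kappa'(c)\ge1$, set $u(c)=u'(c)$ and attach to $c$ the play of its parent,
extended by the moves $(\sigma_v,\nu_v)$ and $c$. If $\kappa'(c)<1$, call $c$ a
\emph{stopping vertex} and restart at $c$. Define
\[
\varphi(x)=\max_{c\in V_{n+1}}
s(c)\Bigl(\frac\lambda4\Bigr)^{\max\{0,\;d(x,c)/r_{n+1}-1\}},
\qquad w_{n+1}=\varphi\,w_n.
\]
We have $\varphi(x)\ge s(c)$ when $d(x,c)\le r_{n+1}$. Hence
$\lambda/4\le\varphi\le1/2$. The function $\log_2\varphi$ is Lipschitz with
constant $(L^2+2)/r_{n+1}$, which gives~\eqref{eq-lip} at level $n+1$.

The terms with $d(x,c)>2r_{n+1}$ in the definition of $\varphi(x)$ are less
than $\lambda/4$. So there is $c$ with $d(x,c)\le2r_{n+1}$ and
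$\varphi(x)\le s(c)$. If $v$ is its parent, then
\[
w_{n+1}(x)\le2w_n(c)s(c)\le u(v)\sigma_v(c)=u'(c).
\]
Since also $w_{n+1}(x)\le1$, we get $w_{n+1}(x)\le u(c)$ whether or not $c$ is
a stopping vertex. This proves~\eqref{eq-invariant} at level $n+1$.

\smallskip\noindent\emph{Step 2: the metric.}
Conditions (i) and (ii) of Lemma~\ref{lem-metric} hold with $K=4^{L^3}$. To
check (iii), let $z_1,z_2,\dots$ be a $3r_{n+1}$-chain of diameter at least
$r_n/4$, and choose $c_i\in V_{n+1}$ with $d(z_i,c_i)\le r_{n+1}$. Cut the
$5r_{n+1}$-chain $(c_i)$ into consecutive blocks, ending each block as soon as
its diameter reaches $L^{-5}r_n$. Since
\[
8L\,(L^{-5}r_n+10r_{n+1})+2r_{n+1}\le L^{-3}r_n<r_n/4,
\]
there are at least $8L$ complete blocks, and the points $c_i$ and $z_i$ indexed
by the first $8L$ blocks form a set of diameter at most $L^{-3}r_n$.

Let $G$ be the set of vertices in one of these $8L$ blocks.
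Apply~\eqref{eq-invariant} to any one point of $G$. The resulting vertex $v$ is
eligible for every $c\in G$, and $G$ is a bridge at $v$. By the choice of
parents and~\eqref{eq-admissible},
\[
\sum_{c\in G}s(c)\ge
\sum_{c\in G}\min\Bigl\{\frac12,\frac{\sigma_v(c)}4\Bigr\}\ge\frac1{4L}.
\]
For the indices under consideration, $w_{n+1}(z_i)\ge w_n(z_1)s(c_i)/2$. Thus
each of the $8L$ blocks contributes at least $w_n(z_1)/(8L)$ to the sum in
(iii), and (iii) follows. Let $D$ be the metric given by
Lemma~\ref{lem-metric}.

\smallskip\noindent\emph{Step 3: the stopping vertices cover $X$.}
For a stopping vertex $c\in V_n$, let $B_c$ be the closed ball of radius $4r_n$
about $c$. We claim that each $x\in X$ belongs to $B_c$ for infinitely many
$c$. Every level contains a vertex within $r_n$ of $x$, and the ancestor of
level $i$ of this vertex is within $4r_i$ of $x$. By K\"onig's lemma there is
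an infinite path $c_0,c_1,\dots$ such that $c_n\in V_n$ is the parent of
$c_{n+1}$ and $d(x,c_n)\le4r_n$ for all $n$. Suppose that it contains only
finitely many stopping vertices. After the last restart, the plays attached to
its vertices extend one another. They form an infinite play that follows the
strategy of Player~I, keeps the capital at least $1$, and converges to
$x\in X$. This contradicts the choice of the strategy.

\smallskip\noindent\emph{Step 4: the size of the cover.}
For $v\in V_n$ put $M(v)=2^nu(v)^p/\kappa(v)$. If $c\in V_{n+1}$ has parent
$v$, then
\[
M'(c):=2^{n+1}u'(c)^p/\kappa'(c)=M(v)\nu_v(c).
\]
Each vertex has only one parent, so
$\sum_{V_{n+1}}M'\le\sum_{V_n}M$. We have $M=M'$ except at restarts, and
$M(v)=2^{-n}/\#V_n$ at a restart of level $n$. It follows that
$\sum_{V_n}M\le\sum_{i\le n}2^{-i}<2$ for all $n$.

Let $c\in V_{n+1}$ be a stopping vertex with parent $v$. Then
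$u'(c)^p<2^{-n-1}M'(c)$, and Lemma~\ref{lem-metric} gives
\[
\diam_DB_c\le2w_n(c)\le4u(v)\le4u'(c)/\lambda.
\]
Hence the sum of $(\diam_DB_c)^p$ over the stopping vertices of level $n$ is at
most $C2^{-n}$, with $C$ independent of $n$. For $0<q<p$, H\"older's inequality
and~\eqref{eq-doubling} bound the corresponding sum of $q$th powers by
\[
(C2^{-n})^{q/p}\,(N2^{\gamma Ln})^{1-q/p}.
\]
This is summable in $n$ when $q$ is close enough to $p$. For such $q$, Step~3
gives $\dimH(X,D)\le q<p$.
\end{proof}

\section{Quasisymmetric images of threads}\label{sec-lower}

In this section $Y\subset Z$ is uniformly perfect and $D$ is a quasisymmetric
metric on $Y$. We write $\HH^s_D$ for Hausdorff measure in this metric, and
\[
\omega(x,r)=\diam_D(Y\cap B(x,r))\qquad(x\in Y,\ 0<r\le1).
\]
On a uniformly perfect space the distortion function can be taken to be
$\eta(t)=C\max\{t^\alpha,t^{1/\alpha}\}$ for some $0<\alpha\le1$
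\cite[Theorem 11.3]{Heinonen}. Since $Y\cap B(x,r)$ contains a point whose
distance from $x$ is comparable to $r$, there is a constant $C_0$ such that for
$x,y\in Y$
\begin{gather}
C_0^{-1}\omega(x,d(x,y))\le D(x,y)\le C_0\,\omega(x,d(x,y))
\qquad(x\ne y),\label{eq-omega1}\\
C_0^{-1}\Bigl(\frac sr\Bigr)^{1/\alpha}\le\frac{\omega(y,s)}{\omega(x,r)}
\le C_0\Bigl(\frac sr\Bigr)^{\alpha}
\qquad(0<s\le r\le1,\ d(x,y)\le10r).\label{eq-omega2}
\end{gather}

\begin{lemma}\label{lem-chain}
Let $0<\beta<1$. There is $c_0>0$ with the following property. Suppose that
$x\in Y$, $0<13s\le r\le1$, $0<\delta\le1$, and $G\subset Y\cap B(x,10r)$ is a
finite $13s$-connected set with $\diam G\ge\delta r$. Then
\[
\sum_{y\in G}\Bigl(\frac{\omega(y,s)}{\omega(x,r)}\Bigr)^\beta
\ge c_0\,\delta^{1/\alpha}\Bigl(\frac rs\Bigr)^{\alpha(1-\beta)}.
\]
\end{lemma}

\begin{proof}
Join two points of $G$ at distance at least $\delta r$ by a $13s$-chain in $G$
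without repetitions. The triangle inequality for $D$, together
with~\eqref{eq-omega1} and~\eqref{eq-omega2}, shows that the sum of the ratios
$\omega(y,s)/\omega(x,r)$ is at least a constant times $\delta^{1/\alpha}$.
Each ratio is at most $C_0(s/r)^\alpha$, and the estimate follows.
\end{proof}

We will use the mass distribution principle in the following form.

\begin{lemma}\label{lem-mass}
Let $b>1$ and $s>0$, and let $\mu$ be a Borel probability measure on a compact
set $F\subset Y$. If
$\sup_k\mu(B(z,b^{-k}))/\omega(z,b^{-k})^s<\infty$ for every $z\in F$, then
$\HH^s_D(F)>0$.
\end{lemma}

\begin{proof}
Given $z\in F$ and a small $t>0$, let $k$ be the largest integer such that
$B_D(z,t)\subset B(z,b^{-k})$. Some $y\in Y$ has $D(z,y)<t$ and
$d(z,y)\ge b^{-k-1}$, so $\omega(z,b^{-k})\le Ct$ by~\eqref{eq-omega1}
and~\eqref{eq-omega2}. Thus $\sup_{t>0}t^{-s}\mu(B_D(z,t))$ is finite for every
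$z\in F$. It is bounded on a set of positive outer $\mu$-measure, and this set
has positive $\HH^s_D$-measure.
\end{proof}

Say that a set $\Gamma\subset Z$ \emph{enters} $Y$ if some nonempty relatively
open subset of $\Gamma$ is contained in $Y$.

\begin{lemma}\label{lem-thread}
For every $0<\beta<1$ there is $\eps>0$ such that $\HH^\beta_D(\Gamma\cap Y)>0$
for every $\eps$-thread $\Gamma$ that enters $Y$.
\end{lemma}

\begin{proof}
Choose $b=2^l\ge100$ with $c_02^{-1/\alpha}b^{\alpha(1-\beta)}\ge2$. Put
$s_k=b^{-k}$ and $\Lambda=(C_0b^{1/\alpha})^\beta$, and choose $0<\eps\le1/b$
with $(2\Lambda)^{\eps l}<2$. Let $\Gamma$ be an $\eps$-thread that enters $Y$.
Fix $k_0\ge1$ and $z_{k_0}\in\Gamma$ with
$\Gamma\cap B(z_{k_0},3s_{k_0})\subset Y$.

We define a random sequence $(z_k)_{k\ge k_0}$ in $\Gamma$. Step $k$ is
\emph{free} if a $2s_{k+1}$-chain in $\Gamma$ joins $z_k$ to a point at
distance at least $s_k$ from $z_k$. If the step is not free, let
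$z_{k+1}=z_k$. If it is free, take such a chain, stopped at its first point
outside $B(z_k,s_k)$, and let $G$ be a maximal $5s_{k+1}$-separated subset of
it. These choices are fixed in advance for each value of $(k,z_k)$. Select
$z_{k+1}=y\in G$ with probability proportional to $\omega(y,s_{k+1})^\beta$.

In both cases $d(z_k,z_{k+1})\le s_k+2s_{k+1}$. Hence all later points, and
their limit $z$, lie within $2s_k$ of $z_k$. In particular they lie in
$\Gamma\cap Y$. The possible limits form a compact set $F$; let $\mu$ be the
distribution of $z$. Two sequences that first differ at index $i$ have limits
at distance at least $5s_i-4s_i=s_i$. Therefore $\mu(B(z,s_k))\le\pi_k$, where
$\pi_k$ is the probability of the initial segment $z_{k_0},\dots,z_k$ of the
sequence converging to $z$.

At a free step, $G$ is $12s_{k+1}$-connected and $\diam G\ge s_k/2$. By
Lemma~\ref{lem-chain} and the choice of $b$, the quantity
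$\pi_k/\omega(z_k,s_k)^\beta$ is multiplied by at most $1/2$ at this step. At
any other step it is multiplied by at most $\Lambda$, by~\eqref{eq-omega2}.

If step $k$ is not free, then $lk-1$ is an $\eps$-break of $\Gamma$ at $z$.
Otherwise a $2s_{k+1}$-chain in $\Gamma$ would join $z$ to a point at distance
at least $2s_k$ from $z$. Since $d(z_k,z)=d(z_{k+1},z)\le2s_{k+1}$, placing
$z_k$ in front of this chain would show that the step is free.
By~\eqref{eq-thread}, the steps that are not free have upper density at most
$\eps l$. The choice of $\eps$ now gives $\pi_k/\omega(z_k,s_k)^\beta\to0$
along every possible sequence. As $\omega(z_k,s_k)\le C_0\,\omega(z,s_k)$,
Lemma~\ref{lem-mass} yields $\HH_D^\beta(F)>0$.
\end{proof}

\begin{proposition}\label{prop-lower}
If $Y\subset Z$ is uniformly perfect and $\Cdim Y<p$, then there are $\eps>0$
and $\rho\colon\BB\to[0,\infty)$ with $\sum_B\rho(B)^p<\infty$ such that every
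$\eps$-thread entering $Y$ has infinite $\rho$-length.
\end{proposition}

\begin{proof}
Choose $D$ and $0<\beta<1$ with $\HH_D^{\beta p}(Y)=0$. There are sets
$A_i\subset Y$ with $\sum_i(\diam_DA_i)^{\beta p}<\infty$ that cover each point
of $Y$ infinitely often. Since $Y$ has no isolated points, we may assume that
their diameters are positive. If $2^{-j-1}<\diam A_i\le2^{-j}$, then $A_i$ lies
in a ball $B_i\in\BB_j$, and quasisymmetry gives
$0<\diam_D(B_i\cap Y)\le C\diam_DA_i$. In particular, each ball occurs only
finitely many times among the $B_i$.

Put $\rho(B)=(\diam_D(B\cap Y))^\beta$ if $B$ is one of the $B_i$, and
$\rho(B)=0$ otherwise. Then $\sum_B\rho(B)^p<\infty$. Each point of $Y$ lies in
infinitely many of the selected balls, so $\len_\rho\Gamma<\infty$ implies
$\HH^\beta_D(\Gamma\cap Y)=0$. It remains to apply Lemma~\ref{lem-thread}.
\end{proof}

\section{From trees to threads}\label{sec-threads}

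An $\eps$-thread is \emph{uniform with constant $C$} if, at each of its points
and for every $n$, it has at most $\eps n+C$ breaks in $\{1,\dots,n\}$. Here
and below, breaks are $\eps$-breaks. The next proposition does not require
uniform perfectness.

\begin{proposition}\label{prop-upper}
Let $X\subset Z$ be a Borel set and $p>0$. Suppose that $\dimH(X,D)\ge p$ for
every quasisymmetric metric $D$ on $Z$. Then for every $\eps\in(0,1)$ there is
a compact set $X_\eps\subset X$ with the following property: whenever
$\rho\colon\BB\to[0,\infty)$ and $\sum_B\rho(B)^p<\infty$, the set $X_\eps$
contains a uniform $\eps$-thread of finite $\rho$-length.
\end{proposition}

\begin{proof}
Let $\theta=(\gamma+1)/p$, and choose $L\ge100$ so large that
\begin{equation}\label{eq-L}
L\ge2(4N)^{1/p},\qquad \log_2(104L^5/\eps)+2\theta\le\eps L.
\end{equation}
Proposition~\ref{prop-dichotomy} provides a $p$-tree $(T,m)$ in $X$. Let
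$X_\eps$ be the set of limits of its branches.

Given $\rho$, define for $v\in V_n$
\[
t(v)=r_n^{\theta}+\sum\bigl\{\rho(B)\colon B\in\BB_j,\
(n-1)L<j\le nL,\ \dist(v,B)\le4r_n\bigr\}.
\]
By the doubling property, these sums have a bounded number of terms, and each
ball appears in a bounded number of them. Together with~\eqref{eq-doubling},
this gives $\sum_vt(v)^p<\infty$. For a path $h\in T$, write $|h|$ for its
level and $t(h)$ for the value of $t$ at its last vertex. Put
\[
R(h)=\sum_{g}N^{-|g|}\,t(g)^p,\qquad U(h)=\bigl(R(h)/m(h)\bigr)^{1/p},
\]
where the sum is over all $g\in T$ that extend $h$, including $h$ itself. The
sum is finite because at most $N^n$ members of $T$ end at a given vertex of
level $n$. Since $m\le1$,
\begin{equation}\label{eq-U}
U(h)\ge N^{-|h|/p}\,t(h).
\end{equation}

Let $h\in T$ end at $v$. Define $\sigma$ on $S(v)$ by
$\sigma(c)=4^{-1/p}U(hc)/U(h)$ if $hc\in T$, and $\sigma(c)=1$ otherwise. Then
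\[
4\sum_{c\colon hc\in T}\sigma(c)^pm(hc)
=\frac{m(h)}{R(h)}\sum_{c\colon hc\in T}R(hc)<m(h).
\]
By~\eqref{eq-tree}, $\sigma$ is not admissible. If some bridge at $v$ has
$\sigma$-sum less than $1/L$, let $G(h)$ be such a bridge. Otherwise
$\sigma(c)<\lambda$ for some $c$; in this case let $G(h)=\{c\}$ and call $h$ a
\emph{jump}. In both cases $\sigma<1$ on $G(h)$, so $hc\in T$ for all
$c\in G(h)$.

Let $T'\subset T$ be obtained from the one-vertex path by repeatedly passing
from $h$ to $hc$ with $c\in G(h)$. Let $\Gamma\subset X_\eps$ be the set of
limits of the branches of $T'$. It is nonempty and compact. For $h\in T'$, let
$J(h)$ be the number of jumps among the proper initial segments of $h$. We have
\[
\sum_{c\in G(h)}U(hc)\le4^{1/p}L^{-1}U(h),
\]
and at a jump the right side can be multiplied by $L\lambda\le2^{-L^2/2}$.
Iterating, and then using~\eqref{eq-U} and~\eqref{eq-L}, we obtain
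\begin{equation}\label{eq-key}
\sum_{h\in T',\ |h|=n}2^{J(h)L^2/2}\,t(h)
\le C\Bigl(\frac{(4N)^{1/p}}{L}\Bigr)^n\le C2^{-n}.
\end{equation}
Here and below $C$ may depend on $T$, $L$ and $\rho$, but not on $n$ or $h$.

By~\eqref{eq-limit}, every ball that meets $\Gamma$, apart from finitely many,
contributes to $t(h)$ for some $h\in T'$. Hence~\eqref{eq-key} shows that
$\len_\rho\Gamma<\infty$. Since $t(h)\ge2^{-\theta L|h|}$, it also shows that
\begin{equation}\label{eq-jumps}
L\,J(h)\le2\theta|h|+C\qquad(h\in T').
\end{equation}

It remains to count breaks. Let $x\in\Gamma$ be the limit of a branch of $T'$,
and suppose that the initial segment $h$ of level $n$ of this branch is not a
jump. For each $c\in G(h)$ choose the limit of a branch of $T'$ through $hc$,
taking $x$ for the vertex on the given branch. By~\eqref{eq-limit}, these
points form a $13r_{n+1}$-connected subset of $\Gamma$ that contains $x$ and
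has diameter at least $L^{-5}r_n/2$. Therefore $j$ is not a break at $x$ if
\[
13r_{n+1}/\eps\le2^{-j}\le L^{-5}r_n/4.
\]
This leaves at most $\log_2(104L^5/\eps)$ breaks in the range
$nL<j\le(n+1)L$. If $h$ is a jump, there are at most $L$ breaks in this range.
By~\eqref{eq-jumps} and~\eqref{eq-L}, the number of breaks at $x$ up to $nL$ is
at most $\eps Ln+C$. Thus $\Gamma$ is a uniform $\eps$-thread.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Consider the auxiliary condition
\begin{itemize}
\item[(a$'$)] $\dimH(X,D)\ge p$ for every quasisymmetric metric $D$ on $Z$.
\end{itemize}
Clearly (a) implies (a$'$). Proposition~\ref{prop-upper} shows that (a$'$)
implies (b), and Proposition~\ref{prop-lower} with $Y=X$ shows that (b) implies
(a). The equivalence of (a) and (a$'$) for all $p$ is the last assertion of the
theorem.

Now let $p>1$ and $p'=p/(p-1)$. If (c) holds and $\sum_B\rho(B)^p<\infty$, then
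H\"older's inequality gives
\[
\EE\len_\rho\Gamma=\sum_B\rho(B)\,\PP(\Gamma\cap B\ne\varnothing)<\infty,
\]
and (b) follows.

Finally, assume (a$'$) and fix $\eps$. Let $\mathcal T_k$ be the family of
uniform $\eps$-threads with constant $k$ that are contained in $X_\eps$. This
family is compact in the Hausdorff metric. To see this, let
$\Gamma_i\in\mathcal T_k$ converge to $\Gamma$, and let $x_i\in\Gamma_i$
converge to a given point $x\in\Gamma$. For fixed $n$, pass to a subsequence
along which the set of breaks of $\Gamma_i$ at $x_i$ in $\{1,\dots,n\}$ is
constant. If $j\le n$ is not in this set, choose chains that witness this and
have as few points as possible. Their nonconsecutive points are more than
$\eps2^{-j}$ apart, so their lengths are bounded. A subsequential limit of
these chains shows that $j$ is not a break of $\Gamma$ at $x$. Hence
$\Gamma\in\mathcal T_k$.

Suppose that no $\mathcal T_k$ carries a Borel probability measure
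satisfying~\eqref{eq-energy}. Fix $k\ge1$ with $\mathcal T_k\ne\varnothing$.
The balls $B$ are open, so $\PP(\Gamma\cap B\ne\varnothing)$ is a lower
semicontinuous function of $\PP$ on the weakly compact set of probability
measures on $\mathcal T_k$. Consequently, there is a finite family
$\mathcal F\subset\BB$ such that
\[
\sum_{B\in\mathcal F}\PP(\Gamma\cap B\ne\varnothing)^{p'}>2^{kp'}
\]
for all these measures. In other words, the convex hull of the vectors
$(\mathbf 1_{\Gamma\cap B\ne\varnothing})_{B\in\mathcal F}$,
$\Gamma\in\mathcal T_k$, is disjoint from the closed ball of radius $2^k$ in
$\ell^{p'}(\mathcal F)$. Separate the two sets by a linear functional and take
the absolute values of its coefficients. This gives $\rho_k\ge0$ with
$\|\rho_k\|_{\ell^p}=2^{-k}$ and $\len_{\rho_k}\Gamma\ge1$ for all
$\Gamma\in\mathcal T_k$. The families $\mathcal T_k$ increase with $k$, so
every uniform $\eps$-thread in $X_\eps$ has infinite length with respect to
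$\rho=\sum_k\rho_k\in\ell^p(\BB)$. This contradicts
Proposition~\ref{prop-upper}, and (c) follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
(i) When $p\le1$, every $p$-summable $\rho$ is summable. So for each
$p\in(0,1]$, condition (b) says only that $X$ contains an $\eps$-thread for
every $\eps$.

(ii) Let $p=\Cdim X$ and $s=\dimH X$. For each $k\ge1$, cover $X$ by a family
$\mathcal C_k\subset\BB$ whose radii $r_B$ are at most $1/k$ and satisfy
$\sum_{B\in\mathcal C_k}r_B^{s+1/k}<2^{-k}$. Define $\rho$ by
$\rho(B)^p=\sum_{k\colon B\in\mathcal C_k}r_B^{s+1/k}$, and let $\Gamma$ be the
thread given by (b). The sum of $r_B^{(s+1/k)/p}$ over the balls of
$\mathcal C_k$ that meet $\Gamma$ is at most $\len_\rho\Gamma$ for every $k$.
Hence $\dimH\Gamma\le s/p$.

(iii) We may assume that $p=\Cdim X>0$. The union of the sets $X_{1/k}$,
$k\ge2$, and a countable dense subset of $X$ is $\sigma$-compact and uniformly
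perfect, and it satisfies (b).
\end{proof}

\section{Products, unions, and subsets of the line}\label{sec-applications}

The product inequality rests on the following consequence of H\"older's
inequality.

\begin{lemma}\label{lem-holder}
Let $p,q>0$, and let $a_i$, $b_j$, $\sigma_{ij}$ be positive numbers indexed by
nonempty finite sets. Suppose that $\sum_i\sigma_{ij}^pa_i\ge1$ for every $j$,
and $\sum_j\sigma_{ij}^qb_j\ge1$ for every $i$. Then
$\Sigma:=\sum_{i,j}\sigma_{ij}^{p+q}a_ib_j\ge1$.
\end{lemma}

\begin{proof}
Let $A=\sum_ia_i$ and $B=\sum_jb_j$. H\"older's inequality gives
$\sum_i\sigma_{ij}^{p+q}a_i\ge A^{-q/p}$ for every $j$, so
$\Sigma^p\ge B^pA^{-q}$. By symmetry, $\Sigma^q\ge A^qB^{-p}$. Multiply the two
inequalities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-laws}]
After a common rescaling, both ambient spaces have diameter at most $1$. Let
$N$ satisfy~\eqref{eq-doubling} for both. Put $p=\Cdim X_1$ and $q=\Cdim X_2$.
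The product $Y=X_1\times X_2$ is uniformly perfect and contains isometric
copies of both factors, so we may assume that $p,q>0$. Let $D$ be a
quasisymmetric metric on $Y$, let $0<\beta<1$, and let $\omega$ be as in
Section~\ref{sec-lower}. We show that $\dimH(Y,D)\ge s:=\beta(p+q)$.

Let $L$ be large. By Proposition~\ref{prop-dichotomy} there are a $p$-tree
$(T_1,m_1)$ in $X_1$ and a $q$-tree $(T_2,m_2)$ in $X_2$. Replacing one of them
by the continuations of one of its members, we may assume that they start at
the same level. For $h\in T_1$ let $x_h\in X_1$ be the limit of a branch
through $h$, and define $y_g\in X_2$ for $g\in T_2$ in the same way. When $h$
and $g$ both have level $n$, put $W(h,g)=\omega((x_h,y_g),r_n)$.

Fix such a pair $(h,g)$. For $hc\in T_1$ and $ge\in T_2$ let
\[
\sigma(c,e)=\frac1L\Bigl(\frac{W(hc,ge)}{W(h,g)}\Bigr)^\beta.
\]
We claim that for fixed $e$ the function $\sigma(\cdot,e)$, extended by $1$ to
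the remaining successors, is admissible at the last vertex of $h$. The points
$(x_{hc},y_{ge})$ lie within $8r_n$ of $(x_h,y_g)$. So~\eqref{eq-omega2} gives
$\sigma\ge L^{-1}C_0^{-\beta}2^{-\beta L/\alpha}$, which exceeds
$\lambda=2^{-L^2}$ for large $L$. It remains to consider a bridge $G$ such that
$hc\in T_1$ for all $c\in G$. The points $(x_{hc},y_{ge})$, $c\in G$, form a
$13r_{n+1}$-connected set of diameter at least $L^{-5}r_n/2$. By
Lemma~\ref{lem-chain},
\[
\sum_{c\in G}\sigma(c,e)\ge
c_0L^{-1}(2L^5)^{-1/\alpha}\,2^{\alpha(1-\beta)L}\ge1
\]
for large $L$. This proves the claim. The same argument applies to
$\sigma(c,\cdot)$ for fixed $c$.

By~\eqref{eq-tree}, Lemma~\ref{lem-holder} applies with
$a_c=4m_1(hc)/m_1(h)$ and $b_e=4m_2(ge)/m_2(g)$. In terms of
$\Phi(h,g)=m_1(h)m_2(g)W(h,g)^s$, its conclusion is
\[
\sum_{c,e}\Phi(hc,ge)\ge\frac{L^{p+q}}{16}\,\Phi(h,g)\ge N^2\,\Phi(h,g),
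\]
again for large $L$. Construct a random pair of branches by passing from
$(h,g)$ to $(hc,ge)$ with probability proportional to $\Phi(hc,ge)$. A pair
$(h,g)$ of level $n$ is visited with probability at most
$CN^{-2n}\Phi(h,g)\le CN^{-2n}W(h,g)^s$. Let $\mu$ be the distribution of the
pair of limits, which is carried by a compact subset of $Y$.

Let $z\in Y$. If the pair of limits lies in $B(z,r_n)$, then the vertices of
level $n$ on the two branches are within $5r_n$ of the coordinates of $z$. This
leaves at most $N^{2n+2}$ pairs $(h,g)$, and each of them has
$W(h,g)\le C_0\,\omega(z,r_n)$. Thus $\mu(B(z,r_n))\le C\omega(z,r_n)^s$, and
Lemma~\ref{lem-mass} gives $\HH^s_D(Y)>0$. Letting $\beta\to1$
proves~\eqref{eq-product}.

In~\eqref{eq-union}, only the upper bound needs proof. Let $p$ now be any
number greater than both $\Cdim X_1$ and $\Cdim X_2$. Apply
Proposition~\ref{prop-lower} to $X_i$ to get $\eps_i$ and $\rho_i$, and put
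$\eps=\min\{\eps_1,\eps_2\}$ and $\rho=\rho_1+\rho_2$. An $\eps$-thread
$\Gamma\subset X_1\cup X_2$ either lies in $X_1$, or has the nonempty
relatively open subset $\Gamma\setminus X_1\subset X_2$. In both cases
$\len_\rho\Gamma=\infty$. By Proposition~\ref{prop-upper},
$\Cdim(X_1\cup X_2)<p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-line}]
Let $Z=[0,1]$. The first assertion follows from Lemma~\ref{lem-thread} with
$Y=Z$ and $D(x,y)=|f(x)-f(y)|$.

Suppose that for some $\eps$ the set $E$ contains no $\eps$-thread, and let
$p>0$. By Proposition~\ref{prop-upper} with $\rho=0$, there is a quasisymmetric
metric $D$ on $[0,1]$ with $\dimH(E,D)<p$. It suffices to find a quasisymmetric
homeomorphism $f$ of $\R$ such that
\begin{equation}\label{eq-f}
|f(x)-f(y)|\le C\,D(x,y)^{1/2}\qquad(x,y\in[0,1]),
\end{equation}
since then $\dimH f(E)<2p$.

Let $b\ge3$ be an integer. Divide each $b$-adic interval $I\subset[0,1]$ into
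its $b$ children $J$, and put $\tau(J)=\diam_DJ/\diam_DI$. Call the first and
last children \emph{outer}, and the others \emph{inner}. By quasisymmetry,
$C^{-1}b^{-1/\alpha}\le\tau(J)\le Cb^{-\alpha}$. The inner children cover the
middle third of $I$, so the sum of $\tau(J)$ over them is at least $C^{-1}$.
Here $C$ does not depend on $b$ or $I$. We can therefore fix $b$ so that the
sum of $\tau(J)^{1/2}$ over the inner children is always at least $1$.

Choose $0<\delta\le1/4$ with $\delta\le\tau(J)^{1/2}$ for all $J$. Define a
probability measure $\mu$ on $[0,1]$ by giving each outer child the fraction
$\delta$ of the mass of its parent, and dividing the rest among the inner
children in proportion to $\tau(J)^{1/2}$. The fraction received by $J$ is at
most $\tau(J)^{1/2}$, so
\begin{equation}\label{eq-mu}
\mu(I)\le C(\diam_DI)^{1/2}
\end{equation}
for every $b$-adic interval $I\subset[0,1]$. The fractions are also bounded
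below by a positive constant.

Extend $\mu$ periodically to $\R$. Two adjacent $b$-adic intervals of the same
length, at most $1$, descend through outer children from two adjacent siblings
or from two adjacent unit intervals. Hence their masses are comparable. It
follows that $\mu$ is a doubling measure, so its primitive $f$ is a
quasisymmetric homeomorphism of $\R$. Finally, an interval $[x,y]\subset[0,1]$
is covered by at most two $b$-adic intervals that meet it and have length at
most $b|x-y|$. Their $D$-diameters are at most a constant times $D(x,y)$,
so~\eqref{eq-mu} implies~\eqref{eq-f}.
\end{proof}

\section{AI use disclosure}

This paper, including its proofs, was written by an AI model (Claude,
Anthropic). It has not been checked by a human referee.

\end{document}
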